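\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\K}{\mathbb K}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P^1}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\La}{\Lambda}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\Ker}{Ker}

\title{Local classification of analytic Poisson pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify all pairs of compatible holomorphic or real analytic Poisson structures around every point of a dense open set, with no restriction on the dimension, the corank or the Jordan--Kronecker type. A complete system of invariants is formed by the Kronecker web, the Jordan blocks at the point, and those eigenvalues that are functions on the web. We determine which of these data occur and give an explicit normal form for each.

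The proof rests on a gluing theorem over the projective line of the pencil, which holds at singular points as well.
\end{abstract}

\maketitle

\section{Introduction}\label{sec-1}

All manifolds and tensors in this paper are holomorphic or real analytic, and $\K$ stands for $\C$ or $\R$ accordingly. Statements are local, and real objects are complexified when convenient.

A Poisson pair, or bi-Hamiltonian structure, is a couple $(\La,\La_1)$ of Poisson structures whose sum is again Poisson. At a generic point a single Poisson structure has no invariant other than its rank, whereas a pair usually has functional invariants. The flatness criteria of Turiel \cite{T15} and Izosimov \cite{Iz} decide, for generic pairs in odd dimension, when these invariants vanish. The question behind such criteria is to find all the invariants, that is, to classify Poisson pairs locally.

At each point a pair is a sum of Kronecker blocks and Jordan blocks. The classification at generic points was known in three situations.
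\begin{enumerate}
\item If there are only Jordan blocks, normal forms were found by Turiel \cite{T94}.
\item If there are only Kronecker blocks, an analytic pair is determined by its web. This is due to Gelfand and Zakharevich in corank one \cite{GZ1,GZ2} and to Turiel in general \cite{T00,T10}; see also \cite{Za}.
\item If both kinds occur, Turiel's product theorem \cite{T11} splits an analytic pair into a factor of each kind, provided that the eigenvalues satisfy a certain necessary condition.
\end{enumerate}
That condition often fails, already on the dual space of a Lie algebra of dimension five (example \ref{ex-2}). For such pairs Kozlov has constructed examples with prescribed blocks \cite{Ko1} and has described certain quotients leaf by leaf \cite{Ko2}, but to our knowledge no classification was available. Bolsinov and Zhang \cite{BZ} single out the normal forms in the general case as an open and very difficult problem. Here we solve it for analytic pairs at generic points.

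More precisely, around each point of a dense open set a pair projects onto a manifold $N$ that carries a Kronecker web. Each eigenvalue is either a function on $N$, and then we call it \emph{basic}, or it is \emph{free}. We prove that two pairs are locally isomorphic if and only if they have the same Jordan blocks at the given points and there is an isomorphism of their webs that matches the basic eigenvalues (theorem \ref{teo-2}). Every such isomorphism of webs lifts to the pairs.

The web is arbitrary, and each basic eigenvalue is given by one arbitrary function of $r$ variables, where $r$ is the corank. The only constraint on the blocks is that a free eigenvalue has a single largest one. For all admissible data we write down a normal form (theorem \ref{teo-3}). It shows in particular that, around a generic point, every analytic Poisson pair is a pair of linear Poisson structures on a vector bundle. The three results listed above are special cases, and they are not used in the proofs.

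The method is to regard $\La-t\La_1$ as one object over the projective line of the parameter $t$. Near each value of $t$ it has a simple normal form (section \ref{sec-3}). In section \ref{sec-4} we glue the resulting local equivalences between two pairs into a complex manifold fibred over $\PP$, whose sections form the graph of an isomorphism. This gluing theorem also applies at singular points. The use of twistor spaces in the subject goes back to \cite{GZ1,GZ2,Za}. The objects that we glue are Weinstein's dual pairs \cite{We}, and the use of their Lagrangian bisections is familiar from Morita equivalence; see for instance \cite{BGZ}.

Sections \ref{sec-5} and \ref{sec-6} contain the classification and the normal forms, and section \ref{sec-7} some consequences and examples.

\section{Preliminaries}\label{sec-2}

For a bi-vector $\pi$ we write $\pi(\alpha)=\pi(\alpha,\ )$. The Hamiltonian field of a function $h$ is $\pi(dh)$. The symplectic form $\Omega$ of the leaves is normalized by $i_{\pi(dh)}\Omega=-dh$, so that $\pa_u\wedge\pa_v$ corresponds to $du\wedge dv$.

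Let $(\La,\La_1)$ be a Poisson pair on a connected manifold $M$ of dimension $m$. Set
$$P_t=\La-t\La_1\quad(t\in\C),\qquad P_\infty=\La_1 .$$
The \emph{corank} $r$ of the pair is the least corank of the bi-vectors $P_t(x)$, and a point is \emph{maximal} if this value is attained there. At a maximal point $p$ we always assume that $\La_1(p)$ has corank $r$. This is achieved by a change of basis of the pencil, which can be taken to be the same for two pairs under comparison.

By the Jordan--Kronecker theorem \cite{Th,GZ2}, at a maximal point the complexified pair is a direct sum of blocks of two kinds. There are $r$ \emph{Kronecker blocks}, each with a basis $e_0,\dots,e_\kappa,e'_1,\dots,e'_\kappa$, $\kappa\ge0$, in which
$$P_t=\sum_{j=1}^{\kappa}(e_j-te_{j-1})\wedge e'_j .$$
These bases can be chosen real if the pair is real. A \emph{Jordan block} of size $k$ and eigenvalue $\mu$ is $\C^{2k}$ with $P_t=(\mu-t)B+C$, where
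\begin{equation}\label{eq-BC}
B=\sum_{j=1}^{k}\pa_{u_j}\wedge\pa_{v_j},\qquad
C=\sum_{j=1}^{k-1}\pa_{u_{j+1}}\wedge\pa_{v_j}.
\end{equation}
The \emph{core} $\cK\subset T^*M$ is the sum of the kernels of those $P_t$ for which $t$ is not an eigenvalue. The following facts are read off from the blocks.
\begin{itemize}
\item[(i)] $\cK$ is spanned by the covectors $e_j^*$. The space $E_t=\cK\cap\Ker P_t$ has dimension $r$ for every $t\in\PP$; for finite $t$ it is spanned by the covectors $\sum_jt^je_j^*$, one for each Kronecker block.
\item[(ii)] The span of the $r$ vectors $e_\kappa$ is a complement of the annihilator of $E_t$ for every $t\in\PP\setminus\{0\}$.
\item[(iii)] Let $\cK^\perp$ be the annihilator of $\La_1(\cK)$. The pair of forms induced on $\cK^\perp/\cK$ is the sum of the Jordan blocks.
\item[(iv)] A Jordan block of size $k$ gives the matrix $P_t$ two elementary divisors $(t-\mu)^k$. Kronecker blocks give none.
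\end{itemize}

A maximal point $p$ will be called \emph{regular} if the two conditions below hold.
\begin{enumerate}
\item Near $p$ the eigenvalues are analytic functions $\mu_1,\dots,\mu_s$ with distinct values at $p$, and the sizes of the Jordan blocks of each $\mu_i$ do not depend on the point.
\item Each $\mu_i$ is either \emph{basic}, meaning that $d\mu_i\in\cK$ on a neighbourhood of $p$, or \emph{free}, meaning that $d\mu_i(p)\notin\cK(p)$.
\end{enumerate}
The first condition holds on a dense open set, and there $d\mu_i\in\cK$ is an analytic condition. Hence the regular points form a dense open set. Constant eigenvalues are basic.

A \emph{Kronecker web} of codimension $r$ on a manifold $N$ is a family of foliations $w(t)$, $t\in\PP$, of codimension $r$ and of the form
$$w(\infty)=A,\qquad w(t)=(J-t)A,$$
where $J\colon A\to TN$ is a bundle map and $J-t$ is injective for all $t\in\C$. These are the Veronese webs of \cite{T10}; see also \cite{Za,Pa}. By Kronecker's theorem, each tangent space is a sum of $r$ blocks with bases $e_0,\dots,e_\kappa$, in which $A$ is spanned by the $e_{j-1}$ and $Je_{j-1}=e_j$, $1\le j\le\kappa$. So the annihilators of the $w(t)$ span $T^*N$, and $J$ is determined by the family $w$. If $r=0$ then $N$ is a point.

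We recall how a pair defines a web near a regular point $p$. There $\cK$ has constant rank, and it is spanned by the differentials of Casimirs of finitely many $P_t$. Therefore $\cK=\varpi^*T^*N$ for a local submersion $\varpi\colon M\to N$. For $t$ near $\infty$ the bundle $E_t$ is spanned by differentials of Casimirs, so it descends to an integrable subbundle of $T^*N$. By analytic continuation this holds for every $t$. By (i), the annihilators $w(t)$ of the $E_t$ form a Kronecker web. We put $q_0=\varpi(p)$.

Following \cite{KP,Pa}, a function $\mu$ on $N$ is \emph{self-propelled} if $d\mu(q)$ vanishes on $w(\mu(q))$ at each point $q$. Basic eigenvalues are self-propelled. Indeed, $P_t$ is a Poisson structure on $\C\times M$ with Casimir $t$. Its Hamiltonian flows preserve the rank, hence the hypersurface $t=\mu_i$. Thus $P_{\mu_i}(d\mu_i)=0$, and $d\mu_i\in E_{\mu_i}$ if $\mu_i$ is basic.

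Self-propelled functions are easy to describe. Let $T\ni q_0$ be an $r$-dimensional submanifold transverse to $w(c)$, and for $t$ near $c$ let $z_t\colon N\to T$ be the projection along $w(t)$. A function $\mu$ with $\mu(q_0)=c$ is self-propelled exactly when the hypersurface $t=\mu(q)$ of $\C\times N$ is a union of leaves. In that case the hypersurface also has the equation
\begin{equation}\label{eq-h}
t-h(z_t(q))=0,\qquad\text{where } h=\mu|_T .
\end{equation}
At $(c,q_0)$ the left side has $t$-derivative $1$, because $z_t(q_0)=q_0$. So it differs from $t-\mu$ by an invertible factor. Conversely, for any function $h$ on $T$ with $h(q_0)=c$, solving \eqref{eq-h} for $t$ gives a self-propelled function.

\section{The pencil near an eigenvalue}\label{sec-3}

Let $f$ be a germ of function at a point $o$, with $f(o)=0$ and $df(o)\ne0$. A skew-symmetric matrix of germs \emph{has type $(k_1,\dots,k_d)$ along $f$} if it is congruent, over the ring of germs, to the direct sum of the blocks $f^{k_j}\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ and a zero matrix. Here $k_1\ge\dots\ge k_d\ge0$.

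\begin{lemma}\label{lem-1}
If a matrix has type $(k_1,\dots,k_d)$, then its restriction to any curve transverse to $f=0$ near $o$ has the Smith form
$$\operatorname{diag}(f^{k_1},f^{k_1},\dots,f^{k_d},f^{k_d},0,\dots,0)$$
at the point where $f=0$. Conversely, if this holds for the leaves of one foliation by curves transverse to $f=0$, then the matrix has type $(k_1,\dots,k_d)$.
\end{lemma}

\begin{proof}
The first assertion is clear. For the second, all entries are divisible by $f^{k_d}$, and one of the quotients does not vanish at $o$. Using it as a pivot we split off a block $f^{k_d}\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. The remaining matrix satisfies the hypothesis for $(k_1,\dots,k_{d-1})$, and we conclude by induction.
\end{proof}

Now consider a germ of manifold $(Y,o)$, a submersion $(t,z)\colon Y\to\K\times\K^r$ that vanishes at $o$ and has fibres of dimension $2d$, and a curve $\gamma\ni o$ on which $z=0$ and $t$ is a coordinate. Let $\pi$ be a Poisson structure on $Y$ with Casimirs $t,z$, of type $(k_1,\dots,k_d)$ along $f$. Away from $f=0$ it is symplectic on the fibres; call $\Omega$ the corresponding form. In the rest of this section forms are taken along the fibres.

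\begin{proposition}\label{pro-1}
{\rm(a)} If $f$ is a function of $(t,z)$, there are coordinates $(t,z,u,v)$ such that $u,v$ vanish on $\gamma$ and
$$\Omega=\sum_{j=1}^d d(f^{-k_j}u_j)\wedge dv_j .$$

{\rm(b)} Assume that $k_1\ge1$ and that $df(o)$ vanishes neither on the fibre nor on $\gamma$. Then $k_1>k_j$ for $j\ge2$. Moreover there are coordinates $(t,z,F,g,u,v)$ such that $F=t$ and $g=u=v=0$ on $\gamma$, and
$$\Omega=F^{-k_1}dF\wedge dg+\sum_{j=2}^d d(F^{-k_j}u_j)\wedge dv_j .$$
\end{proposition}

\begin{proof}
We begin with a variant of Weinstein's splitting argument \cite{We}. Put $l=k_d$ and $\rho=f^{-l}\pi$, so that $\rho$ is analytic and $\rho(o)\ne0$. Assume that
\begin{equation}\label{eq-div}
\pi(df)=f^{l+1}Z\quad\text{for an analytic vector field }Z.
\end{equation}
Choose $u$ with $\rho(du)(o)\neq0$. After subtracting a function of $t$, it vanishes on $\gamma$. The Hamiltonian field of $H=f^{-l}u$ is
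$$X=\rho(du)-luZ,$$
which is analytic and non-zero at $o$. Choose $v$ with $X(v)=1$, again vanishing on $\gamma$, and set $V=\rho(dv)$.

Since $\{H,v\}=1$, the fields $X$ and $\pi(dv)=f^lV$ commute. We have $X(f)=-fZ(u)$ and $V(f)=-fZ(v)$. Hence both $X$ and $V$ are tangent to $f=0$, and $[X,V]=lZ(u)V$. At $o$,
$$X(u)=0,\quad X(v)=1,\quad V(u)=-1,\quad V(v)=0 .$$
So $X$ and $V$ span a foliation of dimension two, transverse to the submanifold $Y_1=\{u=v=0\}$, which contains $\gamma$. The projection $\mathrm{pr}\colon Y\to Y_1$ along the leaves preserves $t$, $z$ and the hypersurface $f=0$. Thus $f_1=f|_{Y_1}$ has non-zero differential, and $f_1\circ\mathrm{pr}$ is an invertible multiple of $f$.

The functions constant on the leaves are those that commute with $H$ and $v$, so they are closed under the bracket. Therefore $\pi$ projects to an analytic Poisson structure $\pi_1$ on $Y_1$, and
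$$\Omega=d(f^{-l}u)\wedge dv+\mathrm{pr}^*\Omega_1,$$
where $\Omega_1$ corresponds to $\pi_1$. At the points of $Y_1$ the first term equals $f^{-l}du\wedge dv$. There, in the coordinates $(u,v,\mathrm{pr})$, we get $\pi=f^l\pa_u\wedge\pa_v+\pi_1$. Lemma \ref{lem-1}, applied to curves contained in $Y_1$, shows that $\pi_1$ has type $(k_1,\dots,k_{d-1})$ along $f_1$. The hypothesis of (a), or of (b), passes to $Y_1$.

In case (a), condition \eqref{eq-div} holds with $Z=0$, and $f_1\circ\mathrm{pr}=f$. Repeating the step $d$ times proves the assertion.

In case (b), suppose $d\ge2$. The form $\beta=f^{k_1}\Omega$ is analytic, and its rank at $o$ is twice the number of indices $j$ with $k_j=k_1$. From $d\Omega=0$ we get $f\,d\beta=k_1\,df\wedge\beta$. Hence $\beta=df\wedge\alpha$ at the points of $f=0$, for some $1$-form $\alpha$. So $\beta(o)$ has rank two and $k_1>k_2$.

Take a vector field $Z_0$ tangent to the fibres with $df(Z_0)=0$ and $\alpha(Z_0)=-1$. Then $df=i_{Z_0}\beta+f\eta$ for an analytic $1$-form $\eta$, and
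$$\pi(df)=-f^{k_1}Z_0+f\,\pi(\eta).$$
As $k_1\ge l+1$, this proves \eqref{eq-div}.

We may therefore repeat the step until the fibres have dimension two. On the last manifold, multiply the restriction of $f$ by an invertible function of $t$ to obtain $F$ with $F|_\gamma=t$. The Poisson structure is then $F^{k_1}\rho$ with $\rho$ non-degenerate on the fibres. Choose $g$ vanishing on $\gamma$ with $\rho(dF,dg)=1$, so that the form is $F^{-k_1}dF\wedge dg$.

Finally pull all the functions back to $Y$. The equations of the hypersurface used in the successive steps are invertible multiples of $F$, and these factors are absorbed into the $u_j$.
\end{proof}

\section{Gluing over the projective line}\label{sec-4}

Consider two Poisson pairs of corank $r$ on $m$-manifolds $M$ and $M'$, with pencils $P_t$ and $P'_t$, and maximal points $p$ and $p'$. These points need not be regular. Let $\Sigma\subset\C$ be a finite set that contains $0$ and the eigenvalues at $p$ and $p'$, and put $U=\PP\setminus\Sigma$.

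A \emph{system of Casimirs} on $M$ is a holomorphic map $(t,x)\mapsto z_t(x)\in\C^r$, defined near $U\times\{p\}$, such that $z_t(p)=0$ and the components of $z_t$ are independent Casimirs of $P_t$. Such systems exist. By (ii) there are functions $\xi=(\xi_1,\dots,\xi_{m-r})$, independent and vanishing at $p$, such that $\{\xi=0\}$ is transverse at $p$ to the leaves of $P_t$ for all $t\in U$. One may project onto this submanifold along the leaves. We fix such functions $\xi$ on $M$ and $\xi'$ on $M'$, real if the pairs are real.

\begin{theorem}\label{teo-1}
Let $z_t$ and $z'_t$ be systems of Casimirs on $M$ and $M'$. Assume that for each $c\in\Sigma$ there is a family of Poisson isomorphisms
$$\varphi_t\colon(M,P_t,p)\to(M',P'_t,p'),$$
holomorphic in $(t,x)$ near $(c,p)$, such that $z'_t\circ\varphi_t=z_t$ near $p$ for $t\ne c$. Then there is an isomorphism of Poisson pairs $\Phi\colon(M,p)\to(M',p')$ with $z'_t\circ\Phi=z_t$ for all $t\in U$.

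If the pairs are real, $\Sigma$ is invariant under complex conjugation, and $z,z',\varphi$ commute with the conjugation of $(t,x)$, then $\Phi$ can be taken real.
\end{theorem}

Conversely, an isomorphism of pairs obviously provides such data. So theorem \ref{teo-1} is a necessary and sufficient criterion at every maximal point.

For the proof, let $\Omega_t$ and $\Omega'_t$ be the symplectic forms of the leaves of $P_t$ and $P'_t$, for finite $t\in U$. A \emph{link} over an open set $D\subset\PP$ consists of a neighbourhood $L$ of $D\times\{0\}$ in $D\times\C^{2m}$, holomorphic maps $a\colon L\to M$ and $b\colon L\to M'$, and a holomorphic family $\omega_t$ of closed $2$-forms on the fibres $L_t$, subject to three conditions.
\begin{itemize}
\item[(L1)] $a(t,0)=p$ and $b(t,0)=p'$, and the restrictions of $a$ and $b$ to $L_t$ are submersions at $0$.
\item[(L2)] $\omega_t$ is non-degenerate at $0$ for $t\ne\infty$. If $\infty\in D$, then $t\omega_t$ is holomorphic and non-degenerate at $(\infty,0)$.
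\item[(L3)] For finite $t\in D\cap U$ one has $z_t\circ a=z'_t\circ b$ near $0\in L_t$. On each level set of this map, which we call $\zeta$,
$$\omega_t=a^*\Omega_t-b^*\Omega'_t .$$
\end{itemize}

\begin{lemma}\label{lem-2}
Let $t\in D\cap U$ be finite. Near $0\in L_t$ the map $(\zeta,\xi\circ a,\xi'\circ b)$ is a submersion. The Hamiltonian fields of $\zeta_1,\dots,\zeta_r$ commute and span the tangent spaces of its fibres. Moreover $\Ker da$ is the $\omega_t$-orthogonal of $\Ker db$.
\end{lemma}

\begin{proof}
A level set $G$ of $\zeta$ has codimension $r$, so $\omega_t|_G$ has rank at least $2m-2r$. By (L3) this form is pulled back by $(a,b)$ from a product of two leaves, which has dimension $2m-2r$. Hence $(a,b)|_G$ is a submersion onto that product, and the kernel of its differential is the radical of $\omega_t|_G$. This radical has dimension $r$, so it is the whole orthogonal of $TG$, which is spanned by the Hamiltonian fields of the $\zeta_i$. As these fields are tangent to $G$, the $\zeta_i$ are in involution.

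Finally, $\Ker da$ and $\Ker db$ have dimension $m$ and are tangent to $G$. They are orthogonal by (L3).
\end{proof}

\begin{lemma}\label{lem-3}
There is a link over a small disc around each $c\in\Sigma$.
\end{lemma}

\begin{proof}
We use Weinstein's local symplectic realization \cite{We}, in the form given in \cite{CM}. Take coordinates $x$ on $M$ centred at $p$, and let $\eta\in\C^m$ be small. Let $x^s$, $0\le s\le1$, be the trajectory of $Y=\sum_i\eta_iP_t(dx_i)$ that starts at $x$. On the space of the $(t,x,\eta)$ set
$$a=x,\qquad b=\varphi_t(x^1),\qquad
\omega_t=\int_0^1\sum_i d\eta_i\wedge dx_i^s\;ds .$$
At $\eta=0$ we have $x^s=x$, so $dx^s\equiv dx$ modulo $d\eta$. This gives (L1) and (L2).

Let $t\ne c$. The flow of $Y$ preserves $z_t$, so $z'_t\circ b=z_t\circ a$. A level set of this map is the product of a leaf and a domain of $\C^m$. On it $i_Ya^*\Omega_t=-\sum\eta_idx_i$, and hence $\mathcal L_Ya^*\Omega_t=-\sum d\eta_i\wedge dx_i$. Integrating along the flow gives $(x^1)^*\Omega_t-a^*\Omega_t=-\omega_t$. Since $\varphi_t^*\Omega'_t=\Omega_t$, condition (L3) follows.
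\end{proof}

Next we construct a link over $U$. For each $t\in U$ the functions $(z_t,\xi)$ are coordinates at $p$. The form $t\Omega_t$ corresponds to $t^{-1}P_t$, so it is holomorphic in $t\in U$, including at $\infty$. The radial homotopy formula in the variables $\xi$ gives it a primitive $\sum\theta_j(t,z,\xi)\,d\xi_j$ along the leaves. The differential of this $1$-form in the variables $(z,\xi)$ is a closed $2$-form $\Theta_t$ on $M$ that restricts to $t\Omega_t$ on the leaves. Define $\Theta'_t$ on $M'$ in the same way.

On $U\times\C^{2m}$ use coordinates $(t,z,\xi,\xi',\tau)$ with $\tau\in\C^r$. Let $a$ be the point of $M$ with coordinates $(z,\xi)$, let $b$ be the point of $M'$ with coordinates $(z,\xi')$, and set
\begin{equation}\label{eq-std}
t\omega_t=a^*\Theta_t-b^*\Theta'_t+\sum_{i=1}^r dz_i\wedge d\tau_i .
\end{equation}
A vector in the kernel of the right side has no $z$-component, as one sees by pairing it with the $\pa_{\tau_i}$. It then has no $(\xi,\xi')$-component, and finally no $\tau$-component. So (L2) holds, while (L1) and (L3) are clear. We call this the \emph{standard link}.

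\begin{lemma}\label{lem-4}
Any link over an annulus contained in $U\setminus\{\infty\}$ is isomorphic to the standard one near the zero section. The isomorphism preserves $t$, $a$, $b$, $\omega_t$ and the zero section.
\end{lemma}

\begin{proof}
Let $Y_i$ be the Hamiltonian field of $\zeta_i$ for the form $t\omega_t$. The vectors $Y_i(t,0)\in\C^{2m}$ are independent. Since an annulus is a Stein manifold, there are linear forms $\ell_j(t)$ on $\C^{2m}$, holomorphic in $t$, with $\ell_j(Y_i(t,0))=\delta_{ij}$.

The flows of the $Y_i$, starting from $\{\ell=0\}$, define functions $\tau_j$ that vanish on $\{\ell=0\}$ and satisfy $Y_i(\tau_j)=\delta_{ij}$. By lemma \ref{lem-2}, $(\zeta,\xi\circ a,\xi'\circ b,\tau)$ are coordinates on the fibres, and $Y_i=\pa_{\tau_i}$ in these coordinates.

The form
$$\delta=t\omega_t-a^*\Theta_t+b^*\Theta'_t-\sum d\zeta_i\wedge d\tau_i$$
is closed and is annihilated by the $Y_i$, so it involves only $(\zeta,\xi,\xi')$. By (L3) it vanishes on the level sets of $\zeta$. Apply the radial homotopy formula first in $(\xi,\xi')$ and then in $\zeta$. Both steps give primitives that are combinations of the $d\zeta_i$, with coefficients vanishing at the origin. Thus $\delta=\sum d\zeta_i\wedge dh_i$, where $h_i(t,\zeta,\xi,\xi')$ is holomorphic and $h_i(t,0)=0$. Replacing $\tau_i$ by $\tau_i+h_i$ gives \eqref{eq-std}.
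\end{proof}

\begin{proof}[Proof of theorem \ref{teo-1}]
For small $\varepsilon$, cover $\PP$ by the disjoint discs $D_c=\{|t-c|<2\varepsilon\}$, $c\in\Sigma$, and by the complement $U'$ of the closed discs of radius $\varepsilon$. Take the links of lemma \ref{lem-3} over the $D_c$ and the standard link over $U'$. Lemma \ref{lem-4} provides isomorphisms between them over a neighbourhood of the closure of each $D_c\cap U'$.

Restrict the links to $D_c\times\mathbb B$ and $U'\times\mathbb B$, where $\mathbb B$ is a ball so small that these isomorphisms are defined and injective on $(D_c\cap U')\times\mathbb B$. Identify a point of $(D_c\cap U')\times\mathbb B$ with its image whenever the image lies in $U'\times\mathbb B$. This relation has closed graph, so the result is a Hausdorff complex manifold $L$. It comes with a submersion $L\to\PP$, a section $\sigma$, maps $a\colon L\to M$ and $b\colon L\to M'$, and forms $\omega_t$ on the fibres.

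Let $\nu$ be the normal bundle of $\sigma$, that is, the tangent bundle of the fibres along $\sigma$. By (L1) there is an exact sequence
$$0\longrightarrow\Ker da\longrightarrow\nu\xrightarrow{\ da\ }T_pM\otimes\cO\longrightarrow0 .$$
By lemma \ref{lem-2} and continuity, $\Ker da$ and $\Ker db$ are orthogonal along all of $\sigma$. Hence $\omega$ defines a map
$$\Ker da\longrightarrow(\nu/\Ker db)^*=T^*_{p'}M'\otimes\cO .$$
By (L2) this map is an isomorphism over $\C$, and near $\infty$ it is $t^{-1}$ times an isomorphism. Therefore $\Ker da\cong\cO(-1)^m$. It follows that $H^1(\PP,\nu)=0$ and that $da\colon H^0(\PP,\nu)\to T_pM$ is an isomorphism. By symmetry so is $db\colon H^0(\PP,\nu)\to T_{p'}M'$.

Kodaira's theorem \cite{Kod} states that a compact complex submanifold with $H^1(\nu)=0$ belongs to a maximal holomorphic family of submanifolds, parametrized by a manifold $S$ whose tangent space at the given member is $H^0(\nu)$. In our case, after shrinking $S$, the members are sections $\sigma_s$, $s\in S$. The maps $a\circ\sigma_s$ and $b\circ\sigma_s$ send $\PP$ into coordinate domains, so they are constant. We obtain maps $a_S\colon S\to M$ and $b_S\colon S\to M'$, and we have just seen that both are local isomorphisms. Set $\Phi=b_S\circ a_S^{-1}$.

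Pull $\omega_t$ back to $S$ by $s\mapsto\sigma_s(t)$. This gives a $2$-form on $S$ that depends holomorphically on $t\in\PP$ and vanishes at $t=\infty$. By Liouville's theorem it is zero. Now (L3) says that, for finite $t\in U$, we have $z'_t\circ\Phi=z_t$ and $\Phi^*\Omega'_t=\Omega_t$ on the leaves. Hence $\Phi_*P_t=P'_t$. Two values of $t$ suffice to conclude that $\Phi$ is an isomorphism of pairs. The identity $z'_\infty\circ\Phi=z_\infty$ follows by continuity.

In the real case use real coordinates in lemma \ref{lem-3}. The links are then invariant under conjugation. The only other choice made was that of $\ell$ in lemma \ref{lem-4}, and we replace it by its average with its conjugate. Conjugation now acts on $L$, preserves $\sigma$, and commutes with $a$ and $b$. By maximality it acts on $S$, so $\Phi$ commutes with conjugation.
\end{proof}

When $r=0$ there are no Casimirs, and Darboux's theorem with a parameter deals with $c=0$ if this is not an eigenvalue. So we get the following statement, which holds at all singularities of the recursion operator.

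\begin{corollary}\label{cor-1}
Two germs of holomorphic Poisson pairs, with $\La_1$ and $\La'_1$ symplectic, are isomorphic if and only if, near each eigenvalue $c$ at $p$ or $p'$, there is a holomorphic family of Poisson isomorphisms $(M,P_t,p)\to(M',P'_t,p')$.
\end{corollary}

\section{The classification at regular points}\label{sec-5}

The \emph{spectral data} of a Poisson pair at a regular point $p$ are:
\begin{enumerate}
\item the germ of Kronecker web $(N,w,q_0)$;
\item the distinct numbers $c_i=\mu_i(p)$, each with the list of sizes of its Jordan blocks and with the label ``basic'' or ``free'';
\item for each basic $c_i$, the self-propelled function $\mu_i$ on $N$.
\end{enumerate}
Two sets of spectral data are \emph{isomorphic} if they agree in (2) and there is a diffeomorphism $\psi\colon(N,q_0)\to(N',q'_0)$ such that $\psi_*w(t)=w'(t)$ for all $t$, and $\mu'_i\circ\psi=\mu_i$ for all basic $c_i$.

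\begin{theorem}\label{teo-2}
Two holomorphic, or real analytic, Poisson pairs are isomorphic around regular points $p$ and $p'$ if and only if their spectral data are isomorphic. Moreover, every isomorphism $\psi$ of the spectral data lifts to an isomorphism $\Phi$ of the pairs, with $\varpi'\circ\Phi=\psi\circ\varpi$.
\end{theorem}

\begin{proof}
The spectral data are defined intrinsically, so the condition is necessary. For the converse, identify $N'$ with $N$ by $\psi$, and regard functions on $N$ as functions on both $M$ and $M'$. The two pairs have the same corank $r$. They also have the same dimension $m$, namely $2\dim N-r$ plus twice the sum of all the sizes.

Let $\Sigma=\{0,c_1,\dots,c_s\}$. By (ii) there is a submanifold of $N$ through $q_0$ that is transverse to $w(t)$ for every $t\ne0$. Project onto it along $w(t)$ and use coordinates centred at $q_0$. This gives maps $z_t\colon N\to\C^r$, $t\in U$, which are a system of Casimirs on $M$ and also on $M'$.

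Fix $c\in\Sigma$. In the same way, a transversal to $w(c)$ gives maps $\hat z_t\colon N\to\C^r$ for $t$ near $c$. Their components are independent Casimirs of $P_t$ and of $P'_t$, since their differentials span $E_t$. We apply proposition \ref{pro-1} to the Poisson structure $P_t$ on $Y=\C\times M$ at $o=(c,p)$, with the submersion $(t-c,\hat z)$ and the curve $\gamma=\C\times\{p\}$, and likewise on $\C\times M'$.

If $c=c_i$, then (iv) and lemma \ref{lem-1}, applied to the lines $\C\times\{x\}$, show that $P_t$ has a type along $t-\mu_i$. This type is the list of sizes of $\mu_i$, completed by zeros to length $d=(m-r)/2$. So it is the same for both pairs. There are three cases.
\begin{itemize}
\item If $c=c_i$ is basic, then by \eqref{eq-h} we may take $f=t-h(\hat z)$. This is the same function of $(t,\hat z)$ for both pairs, and part (a) applies.
\item If $c=c_i$ is free, take $f=t-\mu_i$. Since $d\mu_i(p)\notin E_c$, the differential $df(o)$ does not vanish on the fibre. It does not vanish on $\gamma$ either, and part (b) applies.
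\item If $c=0$ is not an eigenvalue, part (a) applies with $f=t$ and all $k_j=0$.
\end{itemize}
In each case the two normal forms coincide, and so do the equations of the two curves $\gamma$. Identifying the coordinates gives a holomorphic family of Poisson isomorphisms $\varphi_t$ with $\varphi_t(p)=p'$ that preserves $\hat z_t$. For $t\ne c$ the maps $z_t$ and $\hat z_t$ define the same foliation of $N$, so near $q_0$ the first is a function of the second. Hence $\varphi_t$ preserves $z_t$.

Theorem \ref{teo-1} now gives an isomorphism $\Phi$ that preserves every $z_t$. The differentials of finitely many $z_t$ span $T^*N$, so $\varpi'\circ\Phi=\varpi$.

In the real case choose the transversal defining $z_t$ to be real. For real $c$, choose a real transversal to $w(c)$ and apply proposition \ref{pro-1} over $\R$. For a couple of non-real values $c,\bar c$, construct $\varphi_t$ near $c$ and define it near $\bar c$ by conjugation. Then $\Phi$ is real.
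\end{proof}

\begin{remark}\label{rem-1}
By proposition \ref{pro-1}(b), the largest size of a free eigenvalue occurs only once. For symplectic pairs this follows from \cite{T94}; see also \cite{Ko1}. We show next that the spectral data are subject to no other constraint.
\end{remark}

\section{Normal forms}\label{sec-6}

Let arbitrary data (1), (2), (3) as in section \ref{sec-5} be given, with $\mu_i(q_0)=c_i$ for the basic $c_i$. Assume that the largest size of each free $c_i$ occurs only once. We first take $\K=\C$.

We start from the known Kronecker pair associated with the web \cite{Za,T10,Pa}. Let $n=\dim N$, let $\epsilon_1,\dots,\epsilon_{n-r}$ be a frame of $A=w(\infty)$, and put $Z_a(t)=(J-t)\epsilon_a$. Write
$$[Z_a(t),Z_b(t)]=\sum_e \Gamma_{ab}^e(t)\,Z_e(t).$$
The functions $\Gamma_{ab}^e(t)$ are entire in $t$. They are $O(t)$ at infinity, because $Z_a(t)/t\to-\epsilon_a$. So they are affine in $t$. On $N\times\K^{n-r}$, with coordinates $y_a$ on the second factor, set
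\begin{equation}\label{eq-w}
\La^w-t\La_1^w=\sum_a\pa_{y_a}\wedge Z_a(t)
+\frac12\sum_{a,b,e}\Gamma_{ab}^e(t)\,y_e\,\pa_{y_a}\wedge\pa_{y_b}.
\end{equation}
This is the canonical Poisson structure on the dual bundle of the foliation $w(t)$. For every $t\in\PP$ its kernel is the annihilator of $w(t)$ in $T^*N$.

For each free $c_i$ add a plane with coordinates $(\mu_i,\nu_i)$, and set
$$\La_1^0=\La_1^w+\sum_{\rm free}\pa_{\mu_i}\wedge\pa_{\nu_i},\qquad
\La^0=\La^w+\sum_{\rm free}\mu_i\,\pa_{\mu_i}\wedge\pa_{\nu_i}.$$
This is a Poisson pair on a manifold $M_0$. Every $\mu_i$, basic or free, is now a function on $M_0$, and
\begin{equation}\label{eq-X}
\La^0(d\mu_i)=\mu_iX_i,\qquad\text{where } X_i=\La_1^0(d\mu_i).
\end{equation}
For a basic $\mu_i$ this says that it is self-propelled, and $X_i=-\sum_a\epsilon_a(\mu_i)\pa_{y_a}$. For a free one, $X_i=\pa_{\nu_i}$.

Let $k_1\ge k_2\ge\dots$ be the sizes attached to $c_i$. Define $V_i$ as a direct sum of spaces $\K^{2k}$, where $k$ runs through
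$$k_1,k_2,\dots\ \text{ if $c_i$ is basic},\qquad
k_1-1,k_2,\dots\ \text{ if $c_i$ is free}.$$
Let $B_i$ and $C_i$ be the sums of the bi-vectors \eqref{eq-BC} of these summands. Let $W_i$ be the sum of their vector fields
$$\sum_{j=1}^k\bigl((1-j)\,u_j\pa_{u_j}+j\,v_j\pa_{v_j}\bigr).$$
If $c_i$ is free and $V_i\ne0$, add to $W_i$ the constant field $\pa_{u_1}$ of the first summand. On $M=M_0\times\prod V_i$ set
\begin{equation}\label{eq-nf}
\La_1=\La_1^0+\sum_iB_i,\qquad
\La=\La^0+\sum_i\bigl(\mu_iB_i+C_i+W_i\wedge X_i\bigr).
\end{equation}
The base point lies over $q_0$, has $\mu_i=c_i$ for the free $c_i$, and has all other coordinates zero.

Real data consist of a real web, together with items (2) and (3) that are invariant under conjugation. We then take real coordinates for the real $c_i$, and mutually conjugate complex coordinates for each couple $c_i,\bar c_i$. With this convention \eqref{eq-nf} is a real pair.

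\begin{theorem}\label{teo-3}
The bi-vectors \eqref{eq-nf} form a Poisson pair. Its base point is regular, and its spectral data are the given ones.

Consequently every holomorphic or real analytic Poisson pair is isomorphic, around any regular point, to the pair \eqref{eq-nf} built from its own spectral data.
\end{theorem}

\begin{proof}
We may assume $\K=\C$. Fix $t$ and work where $t\ne\mu_i$ for all $i$. Put $P_t^0=\La^0-t\La_1^0$ and $s_i=\log(\mu_i-t)$. Let $\Psi$ be the local diffeomorphism of $M$ that is the identity on $M_0$ and acts on each $V_i$ by the flow of $W_i$ at time $s_i$. This flow multiplies $B_i$ by $e^{s_i}=\mu_i-t$ and preserves $C_i$. Moreover
$$\Psi_*P_t^0=P_t^0+\sum_iW_i\wedge P_t^0(ds_i)+\sum_{i<j}P_t^0(ds_i,ds_j)\,W_i\wedge W_j .$$
By \eqref{eq-X} we have $P_t^0(ds_i)=X_i$. Also
$$(\mu_i-t)\La_1^0(d\mu_i,d\mu_j)=P_t^0(d\mu_i,d\mu_j)=(\mu_j-t)\La_1^0(d\mu_i,d\mu_j),$$
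so the last sum vanishes. Therefore
$$\La-t\La_1=\Psi_*\Bigl(P_t^0+\sum_i(B_i+C_i)\Bigr).$$
The right side is a Poisson structure of corank $r$. By continuity $\La-t\La_1$ is Poisson everywhere and for every $t$, so \eqref{eq-nf} is a Poisson pair. Clearly $\La_1$ has corank $r$.

A covector $\alpha\in T^*N$ vanishes on all the $W_i$ and $X_i$. Hence $P_t(\alpha)$ is given by \eqref{eq-w}. It follows that, when $t$ differs from all the $\mu_i$, the kernel of $P_t$ is the annihilator of $w(t)$. So the core is $T^*N$ and the web is $w$.

The space $\cK^\perp$ is the annihilator of the $\pa_{y_a}$. By (iii), the Jordan blocks are those of the direct sum of the following pencils:
\begin{align*}
&(\mu_i-t)B_i+C_i&&\text{on }V_i,&&c_i\text{ basic},\\
&(\mu_i-t)(\pa_{\mu_i}\wedge\pa_{\nu_i}+B_i)+C_i+W_i\wedge\pa_{\nu_i}&&\text{on }\C^2\oplus V_i,&&c_i\text{ free}.
\end{align*}
The first has the required sizes. So does the second if $V_i=0$.

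Otherwise drop the index $i$. Let $\omega$ be the symplectic form of $B$, and define the nilpotent operator $Q$ on $V$ by $C(\alpha)=Q(B(\alpha))$. All the forms $\omega(Q^j\,\cdot\,,\cdot)$ are skew-symmetric. The operator $R$ defined by $(\La-\mu\La_1)(\alpha)=R(\La_1(\alpha))$ on $\C^2\oplus V$ is nilpotent, and
$$R\,\pa_\mu=W,\qquad R\,\pa_\nu=0,\qquad Rv=Qv+\omega(W,v)\,\pa_\nu\quad(v\in V).$$
Put $h=k_1-1$. Then $Q^h=0$, since $h\ge k_2$. Near the base point $Q^{h-1}W\ne0$, thanks to the term $\pa_{u_1}$.

Choose $W'$ with $\omega(Q^{h-1}W,W')\ne0$. The vectors $Q^jW$ and $Q^jW'$, $0\le j<h$, span a symplectic $Q$-invariant subspace $V'$, which is a block of size $h$. Its orthogonal in $V$ therefore has sizes $k_2,k_3,\dots$, and $R=Q$ on it.

The space $\C^2\oplus V'$ is $R$-invariant, has dimension $2k_1$, and $R^{k_1-1}\pa_\mu=Q^{h-1}W\ne0$. Since the Jordan cells of $R$ come in equal pairs, this space is a single block of size $k_1$.

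Thus the sizes are the prescribed ones at all points near the base point. The labels are correct because the core is $T^*N$. The last assertion follows from remark \ref{rem-1} and theorem \ref{teo-2}.
\end{proof}

\section{Consequences and examples}\label{sec-7}

The pair associated with a web is linear on the fibres of a vector bundle. This feature turns out to be shared by all analytic pairs.

\begin{corollary}\label{cor-2}
Around a regular point, every analytic Poisson pair is isomorphic to a pair of linear Poisson structures on a vector bundle, near a point of the zero section. Equivalently, it is dual to a pair of compatible Lie algebroid structures.
\end{corollary}

\begin{proof}
In \eqref{eq-nf}, take as base coordinates those of $N$, the free $\mu_i$ and the $u_j$. Take as fibre coordinates the $y_a$, the $\nu_i$ and the $v_j$. Then two base coordinates commute, the bracket of a base coordinate with a fibre coordinate is a function on the base, and the bracket of two fibre coordinates is linear on the fibres.
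\end{proof}

\begin{corollary}\label{cor-3}
Around a regular point, every analytic Poisson pair is the product of a symplectic pair and a pair all of whose eigenvalues are basic and non-constant.
\end{corollary}

\begin{proof}
In \eqref{eq-nf}, the terms of a free eigenvalue involve only the variables of $\K^2\times V_i$. For a constant eigenvalue $X_i=0$, so its terms involve only $V_i$.
\end{proof}

\begin{remark}\label{rem-2}
If every basic eigenvalue is constant, corollary \ref{cor-3} is the product theorem of \cite{T11}. Conversely, in the product of a Kronecker pair and a symplectic one every basic eigenvalue is constant. When there are no eigenvalues, theorem \ref{teo-2} is the result of \cite{GZ1,T00}. When $N$ is a point, theorem \ref{teo-3} gives the analytic case of the classification in \cite{T94}.

Theorem \ref{teo-3} also shows that a pair is flat at a regular point exactly when its web is flat and its eigenvalues are constant.

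Analyticity cannot be dropped from our results, since the product theorem already fails for $C^\infty$ pairs \cite{T11}.
\end{remark}

\begin{example}\label{ex-1}
A basic eigenvalue can carry a functional invariant that the web does not detect. On $N=\K^2$ take the flat web spanned by $\pa_{x_1}-t\pa_{x_2}$. Its self-propelled functions are the solutions of the Hopf equation $\pa_{x_1}\mu=\mu\,\pa_{x_2}\mu$. They are defined by $\mu=h(x_2+\mu x_1)$, with $h$ arbitrary. For one block of size one, \eqref{eq-nf} is the pencil
$$P_t=\pa_y\wedge\bigl(\pa_{x_1}-t\pa_{x_2}+(\pa_{x_2}\mu)\,v\,\pa_v\bigr)+(\mu-t)\,\pa_u\wedge\pa_v$$
on $\K^5$. An automorphism of the web has scalar differential, so if it fixes the origin it is a homothety. By theorem \ref{teo-2}, the pairs given by $h$ and $h'$ are isomorphic at the origin if and only if $h'(x)=h(\lambda x)$ for some $\lambda\ne0$.
\end{example}

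\begin{example}\label{ex-2}
Consider the Lie algebra with basis $y,x_1,x_2,u,v$ and non-zero brackets
$$[y,x_1]=x_1,\qquad[y,x_2]=bx_2,\qquad[y,v]=v,\qquad[u,v]=x_1,$$
where $b\ne0$. Let $\La$ be the Lie--Poisson structure on its dual space. Let $\La_1$ be the value of $\La$ at the point where $x_1=x_2=1$ and the other coordinates vanish. This is a linear Poisson pair in the sense of \cite{T15}, and
$$P_t=\pa_y\wedge\bigl((x_1-t)\pa_{x_1}+b(x_2-t)\pa_{x_2}+v\pa_v\bigr)+(x_1-t)\,\pa_u\wedge\pa_v .$$
Where $x_1\ne x_2$, this is the normal form \eqref{eq-nf} for the web spanned by $(x_1-t)\pa_{x_1}+b(x_2-t)\pa_{x_2}$ and the basic eigenvalue $\mu=x_1$. As $\mu$ is not constant, the pair is nowhere the product of a Kronecker pair and a symplectic one.
\end{example}

\begin{thebibliography}{99}

\bibitem{BGZ} F. Bischoff, M. Gualtieri, M. Zabzine, \emph{Morita equivalence and the generalized K\"ahler potential}, J. Differential Geom. 121 (2022); arXiv:1804.05412.

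\bibitem{BZ} A. Bolsinov, P. Zhang, \emph{Jordan--Kronecker invariants of finite-dimensional Lie algebras}, Transform. Groups 21 (2016), 51--86; arXiv:1211.0579.

\bibitem{CM} M. Crainic, I. M\u arcu\c t, \emph{On the existence of symplectic realizations}, J. Symplectic Geom. 9 (2011), 435--444.

\bibitem{GZ1} I. M. Gelfand, I. Zakharevich, \emph{Webs, Veronese curves, and bihamiltonian systems}, J. Funct. Anal. 99 (1991), 150--178.

\bibitem{GZ2} I. M. Gelfand, I. Zakharevich, \emph{On the local geometry of a bihamiltonian structure}, The Gelfand Mathematical Seminars 1990--1992, Birkh\"auser, 1993, 51--112.

\bibitem{Iz} A. Izosimov, \emph{Flat bi-Hamiltonian structures and invariant densities}, Lett. Math. Phys. 106 (2016); arXiv:1302.2931.

\bibitem{Kod} K. Kodaira, \emph{A theorem of completeness of characteristic systems for analytic families of compact submanifolds of complex manifolds}, Ann. of Math. 75 (1962), 146--162.

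\bibitem{Ko1} I. K. Kozlov, \emph{Realization of Jordan--Kronecker invariants by Lie algebras}, arXiv:2307.08642.

\bibitem{Ko2} I. K. Kozlov, \emph{Local bi-integrability of bi-Hamiltonian systems, Part II: Real smooth case}, arXiv:2410.21642.

\bibitem{KP} B. Kruglikov, A. Panasyuk, \emph{Veronese webs and nonlinear PDEs}, J. Geom. Phys. 115 (2017), 45--60.

\bibitem{Pa} A. Panasyuk, \emph{Kronecker webs, Nijenhuis operators, and nonlinear PDEs}, Banach Center Publ. 117 (2019), 177--210.

\bibitem{Th} R. C. Thompson, \emph{Pencils of complex and real symmetric and skew matrices}, Linear Algebra Appl. 147 (1991), 323--371.

\bibitem{T94} F.-J. Turiel, \emph{Classification locale simultan\'ee de deux formes symplectiques compatibles}, Manuscripta Math. 82 (1994), 349--362.

\bibitem{T00} F.-J. Turiel, \emph{Tissus de Veronese analytiques de codimension sup\'erieure et structures bihamiltoniennes}, C. R. Acad. Sci. Paris S\'er. I 331 (2000), 61--64.

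\bibitem{T10} F.-J. Turiel, \emph{On the local theory of Veronese webs}, arXiv:1001.3098.

\bibitem{T11} F.-J. Turiel, \emph{The local product theorem for bihamiltonian structures}, arXiv:1107.2243.

\bibitem{T15} F.-J. Turiel, \emph{Flatness of generic Poisson pairs in odd dimension}, arXiv:1501.03932.

\bibitem{We} A. Weinstein, \emph{The local structure of Poisson manifolds}, J. Differential Geom. 18 (1983), 523--557.

\bibitem{Za} I. Zakharevich, \emph{Kronecker webs, bihamiltonian structures, and the method of argument translation}, Transform. Groups 6 (2001), 267--300.

\end{thebibliography}

\end{document}
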